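\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\LARGE Balances, Hardy fields and\\[0.2cm] the instability of equilibria}
\end{center}
\begin{center}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{Abstract}
\end{center}

Isolated equilibria of real analytic vector fields on $\R^n$ are studied with no assumption on their leading terms.
It is proved that a trajectory enters the equilibrium with a definite tangent if the index is not $1$,
and that such a trajectory leaves it if the index is not $(-1)^n$.
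Consequently, in every odd dimension, an isolated equilibrium of an analytic system with an invariant volume is unstable.
This settles the analytic case of a conjecture which Kozlov and Treschev proved for semi-quasihomogeneous systems
and disproved for $C^\infty$ systems, and it extends a theorem of Brunella from dimension three to all odd dimensions.
The notion of a balance is generalized to systems without weights by means of blow-ups,
and the generalized balances are turned into solutions by the theory of Hardy fields.
The results also hold for smooth vector fields satisfying a \L ojasiewicz inequality.
\\

\noindent \textbf{Keywords}: Lyapunov stability; index; balance; blow-up; Hardy field

\section{Introduction}

An equilibrium $x=0$ of a differential equation
\begin{equation}
\frac{dx}{dt}=X(x),\quad x\in \R^n,\quad X(0)=0
\label{ode}
\end{equation}
is called stable if solutions starting sufficiently near $0$ remain in any prescribed neighborhood of $0$ for all $t\geq 0$.
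A nonzero solution is called incoming if $x(t)\to 0$ as $t\to +\infty$, and outgoing if $x(t)\to 0$ as $t\to -\infty$.
It is called characteristic if, in addition, the direction $x(t)/|x(t)|$ converges.
Since Lyapunov, a basic way to prove instability has been to find an outgoing solution.
A real nonzero eigenvalue of $DX(0)$ provides a characteristic solution.
In particular, a nondegenerate equilibrium always has one when $n$ is odd.
We ask what remains of this fact for degenerate equilibria.

For an isolated equilibrium, the index $\ind (X)$ is the degree of the map $X/|X|$ on a small sphere around $0$.
Suppose first that $X$ is quasihomogeneous, that is,
\begin{equation*}
X_i(\lambda^{a_1}x_1,\cdots ,\lambda^{a_n}x_n)=\lambda^{a_i+d}X_i(x),\quad \lambda>0,
\end{equation*}
for positive weights $a_1,\cdots ,a_n$ and $d>0$.
Let $E_a=\sum a_ix_i\,\partial/\partial x_i$ be the Euler vector field. A root $\xi\neq 0$ of
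\begin{equation}
X(\xi)=-c\,E_a(\xi),\quad c>0
\label{bal}
\end{equation}
gives the incoming solution $x_i(t)=\xi_i\,(cdt)^{-a_i/d}$.
For $c=d=1$, such a root is known as a balance in the theory of the Painlev\'e test.
Chiba \cite[Sec.~4]{Chi} identified balances with the fixed points of the vector field induced on the exceptional divisor
of the weighted blow-up, and described solutions tending to the origin by the stable manifolds of these points.
Thus, finding an incoming solution becomes a fixed point problem on a compact space.
Over $\R$, this problem can be solved by topology:
if (\ref{bal}) has no root on a sphere, then $X$ is homotopic to $E_a$ there, so that $\ind (X)=1$.
The solution survives perturbations of higher weight; see Kozlov and Furta \cite{KF}.
Systems having a quasihomogeneous leading part with an isolated zero are called semi-quasihomogeneous.

In general, no such leading part exists. The following results are known.
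\begin{itemize}
\item Kozlov and Treschev \cite{KT} discussed the conjecture that
\textit{in odd dimensions, every isolated equilibrium of a system with an invariant volume is unstable}.
They proved it for semi-quasihomogeneous systems, and gave a $C^\infty$ counterexample whose Taylor series at $0$ vanishes.
This left the analytic case open.
\item Brunella \cite{Bru} proved that an isolated equilibrium of an analytic vector field on $\R^3$
has an incoming or an outgoing solution. This implies the analytic case of the conjecture for $n=3$.
His proof combines index arguments with results on the desingularization of three dimensional vector fields.
\item An asymptotically stable equilibrium has index $(-1)^n$ \cite{KZ}.
On the other hand, Bonatti and Villadelprat \cite{BV} showed that for $n\geq 3$, every integer is the index of an isolated
equilibrium of a $C^\infty$ vector field which is stable in both directions of time.
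\end{itemize}

These counterexamples show that flat behavior has to be excluded. We assume the \L ojasiewicz inequality.
\head{(L)} There exist $\gamma>0$ and an integer $L\geq 1$ such that $|X(x)|\geq \gamma |x|^L$ near $0$.
\medskip

Every real analytic vector field with an isolated zero in $\R^n$ satisfies (L) \cite{Loj}.
The zero need not be isolated in $\C^n$.

\head{Theorem 1.1.}
Let $X$ be a $C^\infty$ vector field near $0\in \R^n$ which vanishes at $0$ and satisfies (L).
\\
(i) If $\ind (X)\neq 1$, then (\ref{ode}) has an incoming characteristic solution.
\\
(ii) If $\ind (X)\neq (-1)^n$, then (\ref{ode}) has an outgoing characteristic solution.
\\
In particular, a characteristic solution exists whenever $n$ is odd.
\medskip

By an invariant volume, we mean a finite Borel measure on a neighborhood of $0$ which is preserved by the local flow
and is positive on nonempty open sets. The Lebesgue measure for a divergence free vector field is an example.

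\head{Theorem 1.2.}
Let $0$ be an isolated equilibrium of a real analytic vector field $X$ on $\R^n$, or more generally, let $X$ be as in Thm.~1.1.
\\
(i) If $0$ is stable, then $\ind (X)=(-1)^n$.
\\
(ii) If $n$ is odd and $X$ has an invariant volume, then $0$ is unstable.
\medskip

Table 1 summarizes the status of the conjecture.
To the best of our knowledge, for $n\geq 4$ these statements were available only under additional hypotheses on $X$.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
class of $X$ & $n=3$ & $n=5,7,\cdots$ \\ \hline \hline
semi-quasihomogeneous & true \cite{KT} & true \cite{KT} \\ \hline
analytic & true \cite{Bru} & true (Thm.~1.2) \\ \hline
$C^\infty$ with (L) & true (Thm.~1.2) & true (Thm.~1.2) \\ \hline
\end{tabular}
\end{center}
\caption{Instability of isolated equilibria with an invariant volume.}
\end{table}

The proof keeps the equation (\ref{bal}) and changes its right hand side.
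In Section 2, we attach to any finite set of polynomials of a certain form a vector field $E$
which replaces $E_a$. It is constructed on a blow-up, and its weights vary from point to point.
Only the polynomials are desingularized, not the vector field $X$.
The degree argument still gives roots of $X=-cE$.

In Section 3, we let the finite set increase. The limit of these roots is a solution of (\ref{ode})
in an ordered differential field which obeys l'H\^opital's rule.
When $X$ is a polynomial vector field, theorems of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH, ADH2}
convert it into an actual non-oscillating solution.
The relation between non-oscillating solutions and valuations goes back to Rosenlicht \cite{Ros},
and Cano, Moussu and Rolin \cite{CMR} used it to study a given trajectory.
Here the valuation is constructed first, and the trajectory is obtained from it.

In Section 4, the variational equation along such a solution is solved with a loss which depends only on $n$.
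This allows us to pass from a Taylor polynomial of $X$ to $X$ itself, and proves Thm.~1.1.
Section 5 contains the proof of Thm.~1.2, an application to mechanics and examples.

\section{Blow-up and Euler vector fields}

Put $\rho (x)=|x|^2$ and $B=\{|x|\leq 1\}$. A vector field acts on functions as a derivation.

In the coordinates $x_i=r^{a_i}\omega_i$, $|\omega|=1$, of the weighted blow-up, we have $E_a=r\,\partial/\partial r$.
Suppose that a function has the form $g=r^hu$, where $u$ is smooth and positive up to $r=0$.
Then $E=-(\log r)E_a$ satisfies
\begin{equation*}
E(\log g)=-\log g+O(1),\quad r\to 0.
\end{equation*}
Neither the weights nor the degree $h$ appear in this formula, and we adopt it as a definition.
Let
\begin{equation*}
\cG=\{ P^2+\rho^l \mid P\in \R[x_1,\cdots ,x_n],\ l=1,2,\cdots \}.
\end{equation*}
Every $g\in \cG$ is positive outside the origin, and $\rho\in \cG$.

\head{Definition 2.1.}
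Let $\Phi\subset \cG$ be a finite set containing $\rho$.
A continuous vector field $E$ on $B\setminus\{0\}$ is called an Euler vector field for $\Phi$ with bound $C\geq 1$ if
\begin{equation}
|E|\leq C,\qquad |E(\log g)+\log g|\leq C\quad (g\in \Phi)
\label{euler}
\end{equation}
on $B\setminus\{0\}$. A point $\xi\neq 0$ such that $X(\xi)=-cE(\xi)$ for some $c>0$ is called a balance of $X$ with respect to $E$.

\head{Proposition 2.2.}
An Euler vector field exists for every $\Phi$.

\head{Proof.}
Let $\mathfrak m=(x_1,\cdots ,x_n)$. For each $g=P^2+\rho^l\in \Phi$, put $I_g=(P)+\mathfrak m^l$.
Expanding $\rho^l$, we can write $g=\sum_\nu h_\nu^2$, where the $h_\nu$ generate $I_g$.
The ideal $I=\prod_{g\in\Phi} I_g$ contains a power of $\mathfrak m$.
By Hironaka's principalization theorem \cite{Hir}, \cite[Chap.~3]{Kol}, there are a real analytic manifold $M$
and a proper analytic map $\pi :M\to \R^n$ with the following properties.
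The map $\pi$ is an isomorphism over $\R^n\setminus\{0\}$, and every $p\in M$ has local coordinates $s=(s_1,\cdots ,s_n)$
centered at $p$ in which the pull-back of $I$ is generated by a monomial.

A factor of an invertible ideal is invertible, and the local ring at $p$ is factorial.
Hence, the pull-back of each $I_g$ is also generated by a monomial $s^\alpha$.
This means that $h_\nu\circ\pi=s^\alpha k_\nu$ with $k_\nu (p)\neq 0$ for some $\nu$. Therefore,
\begin{equation*}
g\circ \pi=s^{2\alpha}u,\qquad u=\sum_\nu k_\nu^2>0
\end{equation*}
near $p$. Define a continuous vector field near $p$ by
\begin{equation*}
E_p=-\sum_{i=1}^n s_i\log |s_i|\,\frac{\partial}{\partial s_i},
\end{equation*}
where $0\log 0=0$. Outside $\pi^{-1}(0)$, we have $s_i\neq 0$ whenever $\alpha_i>0$, and
\begin{equation*}
E_p(\log g\circ\pi)+\log g\circ\pi=\log u+E_p(\log u).
\end{equation*}
On a sufficiently small neighborhood $U_p$ of $p$, the right hand side is bounded for all $g\in\Phi$, and so is $d\pi (E_p)$.
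Cover the compact set $\pi^{-1}(B)$ by finitely many $U_p$, and take a subordinate partition of unity $\{\chi_p\}$.
Both conditions in (\ref{euler}) are preserved by convex combinations.
Thus, $E=\pi_*\bigl(\sum \chi_pE_p\bigr)$ satisfies (\ref{euler}) for some $C$. $\Box$

\head{Example 2.3.}
Let $n=2$ and $\Phi=\{\rho ,g\}$ with $g=x_2^2+\rho^2$. Using the boundedness of $s\log s$ on $(0,2]$, one verifies that
\begin{equation*}
E=-\frac12(\log\rho)\,x_1\frac{\partial}{\partial x_1}-\frac12(\log g)\,x_2\frac{\partial}{\partial x_2}
\end{equation*}
is an Euler vector field. Along the curve $|x_2|=|x_1|^\sigma$ with $1\leq \sigma\leq 2$,
it is asymptotically proportional to $E_a$ with $a=(1,\sigma)$.
Thus, $E$ interpolates between the weights $(1,1)$ and $(1,2)$.

\head{Lemma 2.4.}
Suppose that $0$ is an isolated zero of $X$ with $\ind (X)\neq 1$, and let $E$ be an Euler vector field.
Then, every sufficiently small sphere $|x|=r$ contains a balance with respect to $E$.

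\head{Proof.}
For $r^2<e^{-C}$, (\ref{euler}) with $g=\rho$ shows $E\rho>0$ on the sphere.
Hence, $E$ points outward and has degree $1$.
If there were no balance on the sphere, $(1-\tau)X+\tau E$ would have no zero there for $0\leq \tau\leq 1$.
This would give $\ind (X)=1$. $\Box$

\section{Solutions in Hardy fields}

\subsection{$H$-closed fields}

We recall the facts we need from \cite{ADH, ADH2}.
Let $K$ be an ordered field with a derivation $a\mapsto a'$ and a valuation ring $O$.
We write $a\preccurlyeq b$ if $a\in bO$, and $a\prec b$ if $b\not\preccurlyeq a$.
In particular, $a\prec 1$ means that $a$ lies in the maximal ideal of $O$.
The field $K$ is called a pre-$H$-field if the following conditions hold \cite[Sec.~10.5]{ADH}.
\head{(H1)} $O$ is convex.
\\
\textbf{(H2)} If $a>0$ and $a\notin O$, then $a'>0$.
\\
\textbf{(H3)} If $a,b\neq 0$, $a\preccurlyeq 1$ and $b\prec 1$, then $a'\prec b'/b$.
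\medskip

A Hardy field is a field of germs of real differentiable functions at $t=+\infty$ which is closed under differentiation.
Each of its elements has eventually a constant sign, is eventually monotone, and has a limit in $\R\cup\{\pm\infty\}$.
It is a pre-$H$-field, where $O$ is the ring of bounded germs. The relation $a\prec 1$ then means $a(t)\to 0$.
We regard $\R(t)$ as a Hardy field.

An $\omega$-free newtonian Liouville closed $H$-field is called $H$-closed.
Such a field is a real closed pre-$H$-field in which every element has an antiderivative.
Apart from this, we use only the next theorem. Extensions are understood to preserve the ordering,
the derivation and the relation $\preccurlyeq$.

\head{Theorem 3.1} (Aschenbrenner, van den Dries and van der Hoeven).
\\
(i) Every pre-$H$-field has an $H$-closed extension.
\\
(ii) Any two $H$-closed extensions of $\R(t)$ satisfy the same first order sentences
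in the language of ordered valued differential fields with parameters in $\R(t)$.
\\
(iii) If $K$ is $H$-closed, every monic linear differential operator over $K[\sqrt{-1}]$ is a product of monic operators of order one.
\\
(iv) There exists an $H$-closed Hardy field containing $\R(t)$. Indeed, every maximal Hardy field is $H$-closed.
\medskip

For (i), see \cite[Secs.~10.5, 14.5]{ADH}, and for (iii), see \cite[Secs.~5.8, 14.5]{ADH}.
Part (ii) follows from the quantifier elimination \cite[Thm.~16.0.1]{ADH}.
That theorem uses two additional predicates $\Lambda,\Omega$, but their restrictions to $\R(t)$ are uniquely determined
because $\R(t)$ is grounded \cite[Sec.~16.3]{ADH}.
Part (iv) is the main theorem of \cite{ADH2}; see also the earlier construction in \cite{vdH}.
From now on, $\cH$ denotes a fixed Hardy field as in (iv).

\subsection{The limit of balances}

The goal of this subsection is the following.

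\head{Theorem 3.2.}
Let $X$ be a polynomial vector field with $X(0)=0$ satisfying (L) and $\ind (X)\neq 1$.
Then, there exists $y\in \cH^n$ such that $y'=X(y)$, $y\neq 0$ and $y(t)\to 0$ as $t\to+\infty$.
\medskip

We regard $X$ as a derivation of $\R[x]=\R[x_1,\cdots ,x_n]$.
Since $X(0)=0$, there is a real number $\beta>0$ such that $|X\rho|\leq \beta\rho$ on $B$.
Let $\exp_k$ be the $k$-th iterate of $\exp$.

Let $J$ be the set of all finite subsets of $\cG$ containing $\rho$.
For each $\Phi\in J$, choose an Euler vector field $E_\Phi$ with bound $C_\Phi$.
By Lemma 2.4, there are a point $\xi_\Phi$ in the region where (L) holds and a number $c_\Phi>0$ such that
\begin{equation}
X(\xi_\Phi)=-c_\Phi E_\Phi (\xi_\Phi),\qquad 0<\rho (\xi_\Phi)\leq \frac{1}{\exp_{\#\Phi}(C_\Phi)}.
\label{choice}
\end{equation}
Take an ultrafilter $\mathcal U$ on $J$ which contains the set $\{\Phi \mid g\in \Phi\}$ for every $g\in \cG$.
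It then contains $\{\Phi \mid \#\Phi\geq k\}$ for every $k$.
The ultrapower $\R^*=\R^J/\mathcal U$ is an ordered field containing $\R$, on which $\exp$ and $\log$ are defined componentwise.
Let $\xi\in(\R^*)^n$ and $c,C\in \R^*$ be the classes of $(\xi_\Phi)$, $(c_\Phi)$ and $(C_\Phi)$.
We write $P^*=P(\xi)$ for $P\in\R[x]$, and put $\varepsilon=\rho^*>0$. Define
\begin{eqnarray*}
\cO &=& \{a\in\R^* \mid |a|\leq \exp_k(C) \text{ for some } k\},\\
\cA &=& \{a\in\R^* \mid |a|\leq \varepsilon^{-k} \text{ for some } k\},\\
\cF &=& \{a\in\R^* \mid |a|\leq \varepsilon^{k} \text{ for all } k\},
\end{eqnarray*}
where $k$ runs over the ordinary positive integers.
The set $\cO$ is a convex subring which contains $\R$ and is closed under $\exp$. Hence, for $a>0$,
\begin{equation}
\log a\in \cO \quad \Longrightarrow \quad a\in \cO \ \text{ and }\ a^{-1}\in\cO .
\label{log}
\end{equation}
By (\ref{choice}), $\varepsilon^{-1}$ is larger than every element of $\cO$.
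Thus, $\cA$ is a convex subring, $\cF$ is its maximal ideal, and $\cF\subset\cO\subset\cA$.
The quotient $\cA/\cF$ is an ordered field.

From (\ref{euler}) and (\ref{choice}), we obtain
\begin{equation}
\frac{(Xg)^*}{g^*}\in c\,(\log g^*+\cO)\quad \text{for \textit{all} } g\in\cG .
\label{basic}
\end{equation}

\head{Lemma 3.3.}
\\
(i) $\varepsilon^{L+1}\leq c\leq \beta$. In particular, $c\in \cA\setminus\cF$.
\\
(ii) If $P\in\R[x]$ and $P^*\notin\cF$, then $(XP)^*/P^*\in c\,(\log |P^*|+\cO)$.
\\
(iii) If $P\in\R[x]$ and $P^*\in\cF$, then $(XP)^*\in\cF$.

\head{Proof.}
(i) The assumption (L) and $|E_\Phi|\leq C_\Phi$ give $c\geq \gamma\varepsilon^{L}/C$.
This is at least $\varepsilon^{L+1}$ because $C/\gamma\in\cO$.
Next, (\ref{basic}) for $g=\rho$ gives $c\,|\log\varepsilon+\theta|\leq \beta$ with $\theta\in\cO$.
Since $\log\varepsilon\notin\cO$ by (\ref{log}), we have $|\log\varepsilon+\theta|\geq 1$, and so $c\leq\beta$.

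(ii) Choose $k$ such that $|P^*|\geq\varepsilon^k$, and put
\begin{equation*}
l=2k+1,\qquad g=P^2+\rho^l,\qquad \eta=\varepsilon^l/(P^*)^2\leq\varepsilon .
\end{equation*}
Dividing the identity $Xg=2P\,XP+l\rho^{l-1}X\rho$ by $P^2$ and using (\ref{basic}) for $g$ and $\rho$, we obtain
\begin{eqnarray*}
2\,\frac{(XP)^*}{P^*}&=&(1+\eta)\frac{(Xg)^*}{g^*}-l\eta\,\frac{(X\rho)^*}{\varepsilon}\\
&\in& c\,\bigl((1+\eta)\log g^*-l\eta\log\varepsilon+\cO\bigr).
\end{eqnarray*}
We have $\eta\,|\log\varepsilon|\leq \varepsilon|\log\varepsilon|\leq 1$.
Since $g^*$ lies between $\varepsilon^l$ and a real number, $\eta\log g^*\in\cO$ as well.
Finally, $\log g^*=2\log|P^*|+\log(1+\eta)$ and $\log (1+\eta)\in\cO$. This proves (ii).

(iii) Fix $k\geq 1$ and put $Q=P+\rho^k$. Then $\varepsilon^k/2\leq Q^*\leq 2\varepsilon^k$, so that (ii) applies to $Q$.
Together with (i), it gives
\begin{equation*}
|(XP)^*|\leq |(XQ)^*|+|(X(\rho^k))^*|\leq 2\beta\varepsilon^k\bigl(k|\log\varepsilon|+\theta\bigr)+k\beta\varepsilon^k
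\end{equation*}
for some $\theta\in\cO$. Each of $|\log\varepsilon|$, $\theta$ and any real number is smaller than $\varepsilon^{-1}$.
Hence, $|(XP)^*|\leq\varepsilon^{k-2}$. Since $k$ is arbitrary, $(XP)^*\in\cF$. $\Box$
\medskip

Let $\mathfrak p$ be the kernel of the homomorphism $\R[x]\to\cA/\cF$ which sends $P$ to the class of $P^*$.
It is a prime ideal, and the fraction field $K$ of $\R[x]/\mathfrak p$ is an ordered subfield of $\cA/\cF$.
By Lemma 3.3 (iii), $X$ induces a derivation $a\mapsto a'$ of $K$, which vanishes on $\R$.
Put $O=K\cap(\cO/\cF)$, and let $y_i\in K$ be the class of $x_i$.

\head{Proposition 3.4.}
The field $K$ with the valuation ring $O$ is a pre-$H$-field. The element $y=(y_1,\cdots ,y_n)$ satisfies
\begin{equation}
y'=X(y),\qquad 0\neq\rho(y)\prec 1,
\label{system}
\end{equation}
and $\rho(y)'/\rho(y)\preccurlyeq 1$.

\head{Proof.}
The ring $O$ is convex, and hence it is a valuation ring satisfying (H1).
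An element $a\neq 0$ of $K$ is the class of $a^*=P^*/Q^*$ for some polynomials $P,Q\notin\mathfrak p$.
Since $\cF\subset \cO$, we have $a\in O$ if and only if $a^*\in\cO$.
By Lemma 3.3 (ii),
\begin{equation}
a'/a \ \text{ is the class of }\ c\,(\log|a^*|+\theta_a)\ \text{ for some } \theta_a\in\cO .
\label{dagger}
\end{equation}
By Lemma 3.3 (i), the class $\bar c$ of $c$ is a positive element of $\cA/\cF$.

Suppose $a>0$ and $a\notin O$. Then $\log a^*$ is positive and is not in $\cO$ by (\ref{log}).
Thus, (\ref{dagger}) shows $a'/a\geq\bar c>0$, which proves (H2).

Suppose $a,b\neq 0$, $a\preccurlyeq 1$ and $b\prec 1$.
The element $a'/\bar c$ is the class of $a^*\log|a^*|+a^*\theta_a$.
It belongs to $\cO/\cF$ because $|s\log|s||\leq 1+s^2$.
On the other hand, $(b^*)^{-1}\notin\cO$, so that $\log|b^*|\notin\cO$ by (\ref{log}).
Hence, $b'/(b\bar c)\notin\cO/\cF$. It follows that $b'/b\notin a'O$, which is (H3).

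The equation $y'=X(y)$ holds by the definition of the derivation.
The element $\rho(y)$ is the class of $\varepsilon$, and we have $\varepsilon\notin\cF$ and $\varepsilon^{-1}\notin\cO$.
This gives (\ref{system}). The last assertion follows from $|X\rho|\leq\beta\rho$. $\Box$

\head{Proof of Theorem 3.2.}
By Thm.~3.1 (i), $K$ has an $H$-closed extension $\widehat K$. Take $t\in\widehat K$ with $t'=1$.
If $t\preccurlyeq 1$, then (H3) and Prop.~3.4 give
\begin{equation*}
1=t'\prec\rho(y)'/\rho(y)\preccurlyeq 1,
\end{equation*}
which is absurd. Thus, $t$ is not in the valuation ring.
Further, $t>0$, since otherwise (H2) applied to $-t$ would give $-1>0$.
Hence, $t$ is larger than every real number.
It follows that the ordering, the valuation and the derivation induced on $\R(t)\subset\widehat K$ are those of the Hardy field $\R(t)$.

The existence of $y$ satisfying (\ref{system}) is a first order sentence with parameters in $\R$, and it is true in $\widehat K$.
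By Thm.~3.1 (ii), it is true in $\cH$. In $\cH$, the condition $0\neq \rho(y)\prec 1$ says that $y\neq 0$ and $y(t)\to 0$. $\Box$

\section{The variational equation}

Along the solution given by a balance of a quasihomogeneous system, the variational equation
is equivalent to an Euler system, whose exponents are the Kovalevskaya exponents \cite[Sec.~3]{Chi}.
Along a solution in $\cH^n$, it may have an irregular singularity at $t=\infty$.
Nevertheless, it can be made triangular as in Perron's classical theorem, and the diagonal entries do not oscillate.

\head{Lemma 4.1.}
Let $A$ be an $n\times n$ matrix whose entries are bounded elements of $\cH$.
There is a unitary matrix $U$ over $\cH[\sqrt{-1}]$ such that
\begin{equation*}
D=U^{-1}AU-U^{-1}U'
\end{equation*}
is upper triangular and bounded.

\head{Proof.}
By the cyclic vector lemma \cite[Sec.~2.1]{PS}, the system $v'=Av$ is equivalent to a scalar equation of order $n$.
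By Thm.~3.1 (iii), this equation is written as $(\partial-\mu_n)\cdots(\partial-\mu_1)z=0$ with $\mu_j\in\cH[\sqrt{-1}]$.
In the unknowns $z_1=z$ and $z_{j+1}=(\partial-\mu_j)z_j$, it is an upper triangular system.
Thus, $S^{-1}AS-S^{-1}S'$ is upper triangular for some invertible matrix $S$ over $\cH[\sqrt{-1}]$.

Since $\cH$ is real closed, the Gram--Schmidt process gives a unitary matrix $U=SR$ over $\cH[\sqrt{-1}]$,
where $R$ is invertible and upper triangular. Then
\begin{equation*}
D=R^{-1}(S^{-1}AS-S^{-1}S')R-R^{-1}R'
\end{equation*}
is upper triangular.
The derivative of a bounded element of $\cH$ has a limit, which must be zero.
Hence, $U$, $U^{-1}$ and $U'$ are bounded, and so is $D$. $\Box$

\head{Lemma 4.2.}
Let $A$ be as above, and let $\varphi\in\cH$ be positive. There are $T_0\geq 1$ and $C_0>0$ with the following property.
For each $T\geq T_0$, there is a linear operator $G_T$ which assigns to every continuous $f:[T,\infty)\to\R^n$
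with $\sup |f|/\varphi<\infty$ a $C^1$ solution $v=G_Tf:[T,\infty)\to\R^n$ of $v'=Av+f$ satisfying
\begin{equation}
|v(t)|\leq C_0\,t^{2n}\varphi(t)\,\sup_{s\geq T}\frac{|f(s)|}{\varphi(s)},\qquad t\geq T.
\label{green}
\end{equation}

\head{Proof.}
Only finitely many germs occur below. We take $T_0$ so large that they are represented by $C^1$ functions on $[T_0,\infty)$,
and that their identities, bounds and signs are valid there.

\head{Step 1.}
Consider a scalar equation $z'=\lambda z+h$, where $\lambda\in\cH[\sqrt{-1}]$ and $h$ is continuous with $|h|\leq\psi$
for a given positive $\psi\in\cH$. Let $\Lambda$ be a primitive of $\lambda$, and put
\begin{equation*}
m(s)=s^2\psi(s)\,e^{-\mathrm{Re}\,\Lambda(s)}.
\end{equation*}
Since $m'/m=2/s+\psi'/\psi-\mathrm{Re}\,\lambda$ belongs to $\cH$, the function $m$ is monotone on $[T_0,\infty)$.
Define
\begin{equation*}
z(t)=\int_T^t e^{\Lambda(t)-\Lambda(s)}h(s)\,ds
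\quad\text{or}\quad
z(t)=-\int_t^\infty e^{\Lambda(t)-\Lambda(s)}h(s)\,ds,
\end{equation*}
according as $m$ is nondecreasing or not. In both cases, $m(s)\leq m(t)$ on the interval of integration. Therefore,
\begin{equation*}
|z(t)|\leq e^{\mathrm{Re}\,\Lambda(t)}\,m(t)\int_1^\infty s^{-2}ds=t^2\psi(t).
\end{equation*}
The function $z$ solves the equation and depends linearly on $h$.

\head{Step 2.}
We may assume $|f|\leq\varphi$. The substitution $v=Uz$ gives $z'=Dz+U^{-1}f$.
We solve for $z_n,z_{n-1},\cdots ,z_1$ in this order, applying Step 1 to $z_j$ with $\lambda=D_{jj}$ and $\psi=t^{2(n-j)}\varphi$.
Since $D$ is bounded, induction shows that the inhomogeneous term of the $j$-th equation is at most a constant times this $\psi$.
Hence, $|z_j|$ is at most a constant times $t^{2(n-j+1)}\varphi$. The constants do not depend on $T$.
Since $A$ and $f$ are real, $G_Tf=\mathrm{Re}\,(Uz)$ has the required properties. $\Box$
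\medskip

The exponent $2n$ in (\ref{green}) is independent of $A$.
Hence, we can fix the degree of a Taylor polynomial of $X$ \textit{before} choosing a solution of the truncated system.
For formal power series solutions, the analogous passage to true solutions is due to Kuznetsov \cite{Kuz}.

\head{Proof of Theorem 1.1.}
Since $\ind(-X)=(-1)^n\ind(X)$, part (ii) follows from (i) applied to $-X$.
If $n$ is odd, the hypothesis of (i) or that of (ii) holds. It remains to prove (i). Put
\begin{equation*}
k=2nL+1,
\end{equation*}
and let $Y$ be the Taylor polynomial of $X$ of degree $2k$ at $0$.

\head{Step 1.}
We have $X-Y=O(|x|^{2k+1})$ and $DX-DY=O(|x|^{2k})$. Since $2k+1>L$, we obtain
$|X-Y|\leq |X|/2$ near $0$. Hence, $|Y(x)|\geq\gamma|x|^L/2$ and $\ind(Y)=\ind(X)\neq 1$.
By Thm.~3.2, there is a nonzero $y\in\cH^n$ with $y'=Y(y)$ and $y\to 0$.
Put $w=|y|$, which is a positive element of $\cH$.

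Each $ty_i'$ has a limit in $\R\cup\{\pm\infty\}$, and this limit is zero because $y_i$ is bounded.
Thus, $\gamma tw^L/2\leq t|y'|\to 0$, and
\begin{equation}
t\leq w(t)^{-L}\quad\text{for large } t.
\label{decay}
\end{equation}

\head{Step 2.}
The function $x=y+v$ solves (\ref{ode}) if and only if
\begin{equation*}
v'=Av+F(t,v),\qquad A=DY(y),
\end{equation*}
where
\begin{equation*}
F(t,v)=(X-Y)(y+v)+\bigl(Y(y+v)-Y(y)-DY(y)v\bigr).
\end{equation*}
The entries of $A$ are bounded elements of $\cH$.
For continuous $v:[T,\infty)\to\R^n$, put $\|v\|=\sup|v|/w^k$.
There is a constant $C_1$, independent of large $T$, such that
\begin{equation}
|F(t,v)|\leq C_1w^{2k},\qquad |F(t,v)-F(t,\tilde v)|\leq C_1w^{2k}\|v-\tilde v\|
\label{nonlin}
\end{equation}
for $\|v\|,\|\tilde v\|\leq 1$.
Indeed, $|y+v|\leq 2w$, so that $F=O(w^{2k+1}+|v|^2)$ and $\partial F/\partial v=O(w^{2k}+|v|)$.

Apply Lemma 4.2 with $\varphi=t^{-2n}w^k$. By (\ref{decay}), we have $\varphi\geq w^{k+2nL}=w^{2k-1}$ for large $t$.
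Hence, (\ref{green}) and (\ref{nonlin}) show that the map $\Gamma(v)=G_T\bigl(F(\cdot\,,v)\bigr)$ satisfies
\begin{equation*}
\|\Gamma(v)\|\leq\delta_T,\qquad \|\Gamma(v)-\Gamma(\tilde v)\|\leq\delta_T\|v-\tilde v\|,
\qquad \delta_T=C_0C_1\sup_{t\geq T}w(t).
\end{equation*}
For large $T$, we have $\delta_T<1$, and $\Gamma$ has a fixed point $v$ in the complete metric space $\{\|v\|\leq 1\}$.

\head{Step 3.}
The solution $x=y+v$ satisfies $|x-y|\leq|y|^k$ with $k>1$. Thus, it is nonzero and tends to $0$.
The components of $y/|y|$ are bounded elements of $\cH$, so that they converge.
Therefore, $x/|x|$ converges to the same limit. $\Box$

\head{Remark.}
The proof uses only that $X$ is of class $C^{4nL+3}$.

\section{Stability of equilibria}

\head{Proof of Theorem 1.2.}
Suppose that $0$ is stable. Then there is no outgoing solution, and Thm.~1.1 (ii) gives $\ind(X)=(-1)^n$. This proves (i).

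Assume further that $n$ is odd and that $\mu$ is an invariant volume.
Since $\ind(X)=-1$, Thm.~1.1 (i) gives an incoming solution $x(t)$, which we may assume to be defined for $t\geq 0$.
We derive a contradiction by the usual recurrence argument.
Let $\phi_t$ be the local flow, and take a small $r$ with $0<r<|x(0)|$.
By stability, there is $\delta>0$ such that the open set
\begin{equation*}
V=\bigcup_{t\geq 0}\phi_t\bigl(\{|x|<\delta\}\bigr)
\end{equation*}
lies in $\{|x|<r\}$. The flow is defined for all $t\geq 0$ on the compact set $\overline V$.
Choose $T>0$ such that $x(T)\in V$.
We have $\phi_T(V)\subset V$, and these two sets have the same finite measure.
Hence, the open set $V\setminus\phi_T(\overline V)$ has measure zero, and so it is empty.
It follows that $x(T)\in\phi_T(\overline V)$. By the uniqueness of solutions, $x(0)\in\overline V$, which contradicts $r<|x(0)|$. $\Box$
\medskip

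Kelvin's classical theorem says that a nondegenerate critical point of a potential with an odd Morse index
cannot be stabilized by gyroscopic forces. The nondegeneracy can now be removed.

\head{Corollary 5.1.}
Consider an analytic system $\ddot q=f(q,\dot q)$ on $\R^m$, and suppose that $q=0$ is an isolated zero of $f(q,0)$.
If the index of the vector field $-f(q,0)$ is not $1$, then the equilibrium $(q,\dot q)=(0,0)$ is unstable.
It has both an incoming and an outgoing characteristic solution, however $f$ depends on the velocity.

\head{Proof.}
The vector fields $X_\tau(q,p)=(p,f(q,\tau p))$, $0\leq\tau\leq 1$, all have the same zeros.
Hence, $\ind(X_1)=\ind(X_0)$. The map $X_0$ is the composition of $(q,p)\mapsto(-f(q,0),p)$
with the linear map $(u,p)\mapsto(p,-u)$, whose determinant is $1$.
Thus, $\ind(X_1)$ equals the index of $-f(q,0)$, and both parts of Thm.~1.1 apply with $n=2m$. $\Box$

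\head{Example 5.2.}
Let $H$ be an analytic Hamiltonian function on $\R^{2m}$ with an isolated critical point at $0$.
Its Hamiltonian vector field has the same index as $\nabla H$.
Hence, $0$ is unstable unless $\ind(\nabla H)=1$.
For $H=|x|^2$, the index is $1$ and there is no incoming or outgoing solution.
Thus, the conditions on the index in Thm.~1.1 and on the parity of $n$ in Thm.~1.2 (ii) cannot be dropped.

\head{Example 5.3.}
Let $X$ be a holomorphic vector field on $\C^m$ with an isolated zero at $0$ and $\det DX(0)=0$.
Its index as a vector field on $\R^{2m}$ is the Milnor number, which is at least $2$.
Hence, the real flow of $X$ has incoming and outgoing characteristic solutions.
This applies to the vector fields of G\'omez-Mont and Luengo \cite{GL}, which have no invariant complex analytic curve through $0$.
For them, these solutions cannot be convergent Puiseux series in $1/t$.
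In contrast with the quasihomogeneous case, a class of functions larger than such series is therefore needed in Thm.~1.1.

\end{document}
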